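\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\newcommand{\Hilb}{\operatorname{Hilb}_{\mathrm{pts}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
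\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\vars}{[\mathbf{x},\mathbf{y}]}
\newcommand{\BBname}{Bia{\l}ynicki-Birula}

\begin{document}

\title[Murphy's Law up to retraction]{Murphy's Law up to retraction holds for points on fourfolds and fails on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert scheme of points on $\Aff^n_{\ZZ}$ satisfies Murphy's Law up to retraction if and only if $n\geq 4$; Jelisiejew proved this law for $n\geq 16$. For $n=3$ we show that a prime $p$ never lies in the $p$-th power of the maximal ideal of a local ring of the Hilbert scheme, and that the law fails even among $\FF_p$-schemes. The obstruction comes from a Steinberg symbol on a truncated polynomial ring over the Witt vectors.
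\end{abstract}
\maketitle

\section{Introduction}

Two pointed schemes of finite type over $\ZZ$ have the same \emph{singularity type} if they are joined by a chain of smooth morphisms. Following Vakil~\cite{Vakil}, a moduli space satisfies \emph{Murphy's Law} if all singularity types occur on it. Jelisiejew~\cite{Jel20} introduced a more flexible notion. A space $\mathcal{M}$ satisfies \emph{Murphy's Law up to retraction} if each singularity type has a representative $(Y,\eta)$ which receives a \emph{retraction}, that is, a morphism with a section, from a pointed open subscheme $(X,\xi)$ of $\mathcal{M}$. His main theorem asserts this for the Hilbert scheme of points $\Hilb(\Aff^{16}_{\ZZ})$. He guessed that $16$ can be lowered to $6$ or $4$, and he singled out dimension three as special. This leaves two questions.

\begin{question}\label{q:murphy}
For which $n$ does $\Hilb(\Aff^n_{\ZZ})$ satisfy Murphy's Law up to retraction?
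\end{question}

\begin{question}\label{q:charp}
For which $n$ is there a finite subscheme of $\Aff^n$, over a field of characteristic $p$, which deforms over no local ring with $p\neq 0$?
\end{question}

We know of no published improvement of the bound $16$, although individual pathologies have been found in lower dimensions. There are non-reduced points for $n=6$~\cite{Sza}, generically non-reduced components for $n=4$~\cite{Jel24} and irrational components for $n=12$~\cite{FPS}. In three variables, De Clercq~\cite{DC} recently found commuting triples of matrices over $\FF_p$ with no commuting lift modulo $p^2$. We answer both questions completely.

\begin{theorem}\label{thm:main}
The scheme $\Hilb(\Aff^n_{\ZZ})$ satisfies Murphy's Law up to retraction if and only if $n\geq 4$.
\end{theorem}

The main point of the paper is the failure for $n=3$. The Hilbert scheme of $\Aff^3$ is the critical locus of a function on a smooth scheme, see~\cite{BBS}. This restricts its singularities, but it places no restriction on their retracts: every affine scheme $V(g_1,\ldots,g_r)$ is a retract of the critical locus of $\sum t_ig_i$. The actual obstruction is arithmetic.

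\begin{theorem}\label{thm:three}
Let $\xi$ be a point of $\Hilb(\Aff^3_{\ZZ})$ of residue characteristic $p>0$, and let $\mm$ be the maximal ideal of its local ring. Then $p\notin\mm^p$.
\end{theorem}

Thus every finite subscheme of $\Aff^3$ in characteristic $p$ deforms over an Artin local ring in which $p\neq 0$, and the nilpotency order of this ring is bounded independently of the subscheme. The same holds for commuting triples of matrices (Corollary~\ref{cor:lift}). For triples and $p=3$ the exponent is optimal, by~\cite[Theorem~7.1]{DC}. For $p=2$ the theorem gives liftings modulo $4$. Scavia~\cite{Sca} recently obtained such liftings for representations of groups with a three-dimensional duality, for instance generalized quaternion groups, and we do not claim this phenomenon as new.

The failure persists if one works over $\FF_p$ throughout.

\begin{theorem}\label{thm:equichar}
For every prime $p$ there is an explicit finite local $\FF_p$-algebra $\Lambda$ such that no representative of the singularity type of $\Spec\Lambda$ is a retract of an open subscheme of $\Hilb(\Aff^3_{\FF_p})$.
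\end{theorem}

Our method does not decide whether $\Hilb(\Aff^3_{\mathbb{Q}})$ satisfies the law up to retraction among $\mathbb{Q}$-schemes. We also do not know whether the exponent in Theorem~\ref{thm:three} is optimal for odd $p$.

\smallskip
Let us describe the proof of Theorem~\ref{thm:three}. The commuting equations are the partial derivatives of $f=\tr(X[Y,Z])$. If $p$ lies in their ideal, then $p=v(f)$ for a vector field $v$. This field is tangent to the commuting scheme, and in characteristic $p$ it can be integrated to order $p-1$. We obtain a commuting triple over $\kk[s]/(s^p)$ whose velocity pairs nontrivially with the obstruction to lifting modulo $p^2$. On the other hand, we express this pairing by commutators in a central extension of a special linear group, and the Hall--Witt identity forces it to vanish.

The central extension is given by an explicit Steinberg symbol, modelled on Vostokov's reciprocity formula~\cite{Vos}. Its Steinberg relation is essentially \"Unver's identity for Kontsevich's $1\frac12$-logarithm~\cite[\S3]{Unv}; we verify it directly for all $p$. The special role of the truncation $s^p=0$ is also visible in Hesselholt's work~\cite{Hes}.

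For $n=4$ we follow the plan of~\cite{Jel20}. We build an ideal with trivial negative tangents in the sense of~\cite{Jel19}, and retract the Hilbert scheme onto a torus fixed locus using a \BBname{} decomposition and a unipotent group. The frames of~\cite{Jel20} require extra variables. We avoid this by starting from
\[
J_0=(x_1,x_2)^a+(y_1,y_2)^b+(F),
\]
where $F$ has large bidegree $(k,k)$, and placing the singularity next to the socle. For $k=1$ such ideals, and some of their enlargements by socle elements, were studied by Satriano and Staal~\cite{SS}. For large $k$ there is room near the socle for a truncated second syzygy module of any bigraded module of finite length. As in the Horrocks correspondence~\cite{Hor}, the finite length module can be recovered from its second syzygy. Finally, we encode point-line configurations in bigraded modules; compare~\cite{Erm,Sch} for universality of other fixed loci.

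Section~\ref{sec:pointed} collects formal facts. Section~\ref{sec:tangent} computes tangent spaces, and Section~\ref{sec:BB} treats $n\geq 4$. Section~\ref{sec:symbol}, which is independent of the previous two, proves Theorem~\ref{thm:three} and the remaining half of Theorem~\ref{thm:main}. Section~\ref{sec:after} answers Question~\ref{q:charp} and proves Theorem~\ref{thm:equichar}.

\section{Pointed schemes and retractions}\label{sec:pointed}

A local ring $B$ is a \emph{retract} of a local ring $A$ if there are local homomorphisms $B\to A\to B$ whose composition is the identity. This relation is transitive.

\begin{lemma}\label{lem:spread}
Let $X$ and $Y$ be locally of finite type over $\ZZ$. There is a retraction from a neighbourhood of $\xi\in X$ to a neighbourhood of $\eta\in Y$ if and only if $\OO_{Y,\eta}$ is a retract of $\OO_{X,\xi}$.
\end{lemma}
\begin{proof}
The two local homomorphisms extend to pointed morphisms $f\colon U\to Y$ and $s\colon V\to U$, with $U\subset X$ and $V\subset Y$ open. Shrink $V$ so that $f\circ s$ is the inclusion, and replace $U$ by $f^{-1}(V)$. The converse is clear.
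\end{proof}

\begin{lemma}\label{lem:monotone}
Every local ring of $\Hilb(\Aff^n_{\ZZ})$ is a retract of a local ring of $\Hilb(\Aff^{n+1}_{\ZZ})$.
\end{lemma}
\begin{proof}
The subschemes on which the projection $\Aff^{n+1}\to\Aff^n$ is a closed embedding form an open locus. Projection maps this locus to $\Hilb(\Aff^n_{\ZZ})$, and $\Aff^n\times 0\subset\Aff^{n+1}$ gives a section.
\end{proof}

For $\Sigma\subset\{1,\ldots,m\}\times\{m+1,\ldots,l\}$, let $Y_\Sigma$ be the projective $\ZZ$-scheme parameterizing points $q_1,\ldots,q_m$ and lines $L_{m+1},\ldots,L_l$ in $\PP^2$ such that $q_j\in L_i$ for all $(j,i)\in\Sigma$.

\begin{lemma}[Mn\"ev--Sturmfels universality]\label{lem:mnev}
Every singularity type has a representative $(Y_\Sigma,\eta)$, with $m\geq 4$, such that over $\OO_{Y_\Sigma,\eta}$ we have $q_j=(1:u_j^{-1}:v_j^{-1})$ for units $u_j,v_j$ whose residues are transcendental over the prime field.
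\end{lemma}
\begin{proof}
By the main theorem of~\cite{LV}, the type occurs at a point $\eta'$ of an open part $Y'$ of the subscheme of some $Y_\Sigma$ where $q_1,\ldots,q_4$ is the standard projective frame. The action map $\PGL_3\times Y'\to Y_\Sigma$ is an open immersion. Take for $\eta$ the generic point of the fibre of $\PGL_3\times Y'$ over $\eta'$.
\end{proof}

We will often use the following fact without comment. If a complex $E\to E'\to E''$ of finite free modules over a local ring is exact modulo the maximal ideal, then it is exact and $\coker(E'\to E'')$ is free.

\section{Tangent spaces}\label{sec:tangent}

For a ring $A$ we write $A\vars=A[x_1,x_2,y_1,y_2]$, with $\deg x_i=(1,0)$ and $\deg y_i=(0,1)$. In this section and the next one, \emph{degree}, \emph{graded} and \emph{homogeneous} refer to this $\ZZ^2$-grading. We compare degrees componentwise and write $|d|$ for the sum of the components of $d$. Put $\mm_x=(x_1,x_2)$ and $\mm_y=(y_1,y_2)$.

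Let $\kappa$ be a field with an element $\lambda$ transcendental over the prime field, and let $S=\kappa\vars$. Put $\lambda_i=\lambda^{2^i}$. The ratios $\lambda_i/\lambda_j$ with $i\neq j$ are pairwise distinct, and none is a root of unity. Fix $k\geq 3$ and $a,b\geq 3k$, and define
\begin{equation}\label{eq:frame}
F=\prod_{i=1}^k(x_1y_2-\lambda_ix_2y_1),\qquad J_0=\mm_x^a+\mm_y^b+(F),\qquad c=(a-1,b-1).
\end{equation}
A graded $S$-module $M$ concentrated in degrees $\leq c$ is \emph{level} if, for every $d\leq c$, no nonzero element of $M_d$ is annihilated by $S_{c-d}$. An extension of level modules is level.

\begin{definition}\label{def:framed}
A homogeneous ideal $J\supset J_0$ is \emph{framed} if
\begin{enumerate}
\item[(a)] $J_d=(J_0)_d$ whenever $|d|\leq\max(a,b)+k$,
\item[(b)] $S/J$ is level.
\end{enumerate}
\end{definition}

The setup is symmetric under exchanging $x_i$ with $y_i$, $a$ with $b$, and $\lambda$ with $\lambda^{-1}$.

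\subsection{Non-positive tangents}

Fix a framed ideal $J$. Put $M=S/J$, $R=S/(F)$ and $V_i=S_{(i,0)}$. By (a),
\begin{equation}\label{eq:MR}
M_d=R_d\quad\text{if } d\leq c\text{ and }|d|\leq a+k.
\end{equation}
For a linear map $\varphi$ from $V_a$ to an $S$-module, define
\[
\Delta_\varphi(h)=x_2\varphi(x_1h)-x_1\varphi(x_2h),\qquad h\in V_{a-1}.
\]
Induction on the exponent of $x_2$ in a monomial shows that
\begin{equation}\label{eq:linear}
\Delta_\varphi=0\quad\Longrightarrow\quad x_1^a\varphi(h)=h\varphi(x_1^a)\text{ for all }h\in V_a.
\end{equation}
In the next two lemmas, $\varphi\in\Hom_S(J,M)$ has degree $(\alpha,\beta)$ with $\alpha+\beta\leq 0$.

\begin{lemma}\label{lem:verynegative}
If $\alpha\leq-2$, then $\varphi(\mm_x^a)=0$.
\end{lemma}
\begin{proof}
We may assume $(0,0)\leq(a+\alpha,\beta)\leq c$, since otherwise $M_{(a+\alpha,\beta)}=0$. Then \eqref{eq:MR} applies in degrees $(a+\alpha,\beta)$ and $(a+\alpha+1,\beta)$. So $\varphi$ gives a map $V_a\to R$ with $\Delta_\varphi=0$. Let $g,g'$ be homogeneous polynomials representing $\varphi(x_1^a)$, $\varphi(x_2^a)$. Since $x_1$ is a non-zero-divisor on $R$, by \eqref{eq:linear} it suffices to show that $F$ divides $g$.

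By \eqref{eq:linear} we have $x_2^ag\equiv x_1^ag'$ modulo $F$. Substitute $y_1=x_1$ and $y_2=\lambda_ix_2$. This kills $F$ and turns $g,g'$ into binary forms $g_i,g_i'$ of degree $a+\alpha+\beta$ with $x_2^ag_i=x_1^ag_i'$. If $\alpha+\beta<0$, then $g_i=0$. If $\alpha+\beta=0$, then $g_i=e_ix_1^a$ and $g_i'=e_ix_2^a$ for scalars $e_i$. Evaluating at $(1,0)$ and $(0,1)$ gives
\[
g(1,0,1,0)=e_i=\lambda_i^{\beta}\,g'(0,1,0,1)\quad\text{for all }i.
\]
Here $\beta>0$, so $\lambda_1^\beta\neq\lambda_2^\beta$ and all $e_i$ vanish. In both cases $g$ vanishes on each curve $x_1y_2=\lambda_ix_2y_1$ in $\PP^1\times\PP^1$. Hence $F$ divides $g$.
\end{proof}

A derivation of $S$ induces an $S$-linear map $J\to M$, which we denote by the same symbol.

\begin{lemma}\label{lem:minusone}
If $\alpha=-1$, then exactly one $\kappa$-derivation of $S$ of degree $(\alpha,\beta)$ agrees with $\varphi$ on $\mm_x^a$.
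\end{lemma}
\begin{proof}
For $\beta<0$ there are no nonzero derivations and $\varphi(V_a)=0$. So let $\beta\in\{0,1\}$. Then $\varphi$ maps $V_a$ to $M_{(a-1,\beta)}=S_{(a-1,\beta)}$, and we compute $\Delta_\varphi$ in $S$.

A linear map $\psi\colon V_a\to S_{(a-1,\beta)}$ is determined by $\Delta_\psi$. Indeed, if $\Delta_\psi=0$, then $x_1^a$ divides $\psi(x_1^a)$ by \eqref{eq:linear}, so $\psi(x_1^a)=0$ and $\psi=0$. The derivations in question are $\partial=\ell_1\partial_{x_1}+\ell_2\partial_{x_2}$ with $\ell_i\in S_{(0,\beta)}$, and $\Delta_\partial(h)=(x_2\ell_1-x_1\ell_2)h$. So it suffices to prove that $\Delta=\Delta_\varphi$ is multiplication by an element of $S_{(1,\beta)}$.

Write $F=\sum_jF_jy_1^{k-j}y_2^j$ with $F_j\in V_k$. For $h\in V_{a-k}$ we have $h\varphi(F)=\sum_j\varphi(hF_j)y_1^{k-j}y_2^j$, and by \eqref{eq:MR} this holds in $R$. Taking $h=x_1h'$ and $h=x_2h'$ and eliminating $\varphi(F)$, we get
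\begin{equation}\label{eq:DeltaF}
\sum_j\Delta(h'F_j)\,y_1^{k-j}y_2^j\in(F)\qquad\text{for all }h'\in V_{a-k-1}.
\end{equation}

Let $K=\kappa(u)$ with $u$ an indeterminate. For $v\in K$, let $\delta_v$ be the $K$-linear functional on $V_{a-1}\otimes K$ extending $h\mapsto\Delta(h)(1,u,1,v)$. It is a polynomial of degree at most one in $v$. Put $v_i=\lambda_iu$. Evaluating \eqref{eq:DeltaF} at $(1,u,1,v_i)$ shows that $\delta_{v_i}$ kills all multiples of the binary form
\[
F(x_1,x_2,1,v_i)=\prod_j(\lambda_iux_1-\lambda_jx_2).
\]
Hence $\delta_{v_i}$ is a combination of the evaluations at the $k$ distinct points $(1,u\lambda_i/\lambda_j)$, $j=1,\ldots,k$.

For $i=1,2,3$ these sets of points meet pairwise only in $(1,u)$. Their union has $3k-2\leq a$ elements, so the corresponding evaluations on $V_{a-1}\otimes K$ are independent. Now the relation
\[
(v_2-v_3)\delta_{v_1}+(v_3-v_1)\delta_{v_2}+(v_1-v_2)\delta_{v_3}=0
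\]
shows that $\delta_{v_1}$ and $\delta_{v_2}$, and hence all $\delta_v$, are multiples of the evaluation at $(1,u)$. Therefore $h'\Delta(h)=h\Delta(h')$ for all $h,h'\in V_{a-1}$. Taking $h=x_1^{a-1}$ and $h'=x_2^{a-1}$ shows that the common ratio $\Delta(h)/h$ is a polynomial.
\end{proof}

\begin{proposition}\label{prop:tangents}
Let $J$ be framed and let $(\alpha,\beta)\neq(0,0)$ satisfy $\alpha+\beta\leq0$. Then the $\kappa$-derivations of $S$ of degree $(\alpha,\beta)$ map bijectively onto $\Hom_S(J,S/J)_{(\alpha,\beta)}$.
\end{proposition}
\begin{proof}
By symmetry we assume $\alpha<0$. There are no nonzero derivations with $\alpha\leq-2$. By the two lemmas, it remains to show that $\varphi(\mm_x^a)=0$ implies $\varphi=0$.

Suppose $\varphi(h)\neq0$ for a homogeneous $h\in J$. Since $M$ is level, there is a monomial $\mu$ such that $\varphi(\mu h)$ is a nonzero element of $M_c$. But $\mu h$ has degree $c-(\alpha,\beta)$, so it lies in $\mm_x^a$. This is a contradiction.
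\end{proof}

\subsection{Free modules near the socle}

The next lemma will supply framed ideals.

\begin{lemma}\label{lem:corner}
Let $d_1,\ldots,d_r$ be degrees with $c-(k-2,k-2)\leq d_i\leq c$, and assume $a\geq rk$. Then there are monomials $\gamma_i$ of degree $d_i$ such that the map
\[
\gamma=(\gamma_1,\ldots,\gamma_r)\colon\bigoplus_iS(-d_i)\to S/J_0
\]
is injective in degrees $\leq c$ and has level cokernel.
\end{lemma}
\begin{proof}
Let $\gamma_i$ be the monomial of degree $d_i$ in which $x_2$ has exponent $(i-1)k$ and $y_1$ has exponent zero. Choose a monomial order for which $F$ has leading monomial $\gamma_0=x_2^ky_1^k$.

Record a monomial of degree $c$ by its exponents of $x_2$ and $y_1$. For a monomial $\mu$ of degree $\leq c$, its multiples of degree $c$ form a lattice rectangle $\Box(\mu)$. We have $\Box(\mu)\subset\Box(\mu')$ if and only if $\mu'$ divides $\mu$. Moreover,
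\[
\Box(\gamma_0)=[k,a-1]\times[k,b-1],\qquad\Box(\gamma_i)\subset[(i-1)k,\,ik-2]\times[0,k-2]\quad(i\geq1).
\]
These rectangles are pairwise disjoint and non-adjacent. So a lattice rectangle contained in their union is contained in one of them.

By disjointness, the monomial multiples of $F,\gamma_1,\ldots,\gamma_r$ of degree $\leq c$ have distinct leading monomials. This proves injectivity. It also shows that the initial ideal of $J'=(F,\gamma_1,\ldots,\gamma_r)$ agrees with $(\gamma_0,\ldots,\gamma_r)$ in degrees $\leq c$.

Represent a nonzero element of $(S/J')_d$, $d\leq c$, by a form $h$ whose leading monomial $\mu$ is divisible by none of $\gamma_0,\ldots,\gamma_r$. If $S_{c-d}h\subset J'$, then $\Box(\mu)\subset\bigcup_i\Box(\gamma_i)$. So some $\gamma_i$ divides $\mu$, a contradiction.
\end{proof}

\section{\BBname{} decompositions and retractions}\label{sec:BB}

Let $\HH=\Hilb(\Aff^4_{\ZZ})$. Let $\HH^0\subset\HH$ be the fixed locus of the torus $\mathbb{G}_m^2$ which defines the grading; it parameterizes homogeneous ideals. We pass from $\HH$ to $\HH^0$, then to graded modules, and then to $Y_\Sigma$. The first step adapts the argument of~\cite[\S4]{Jel20}.

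\begin{proposition}\label{prop:BB}
Let $J$ be a framed ideal with $a<b$, and let $\xi\in\HH^0$ be the underlying point. Then $\OO_{\HH^0,\xi}$ is a retract of $\OO_{\HH,\xi}$.
\end{proposition}
\begin{proof}
Give $\ZZ^2$ the total order $\prec$ which compares $(\alpha,\beta)$ first by $\alpha+\beta$ and then by $\alpha$. In this proof \emph{negative} refers to $\prec$. Let $G$ be the group scheme of substitutions
\[
x_i\mapsto x_i+(\text{linear form in }y_1,y_2)+\text{constant},\qquad y_i\mapsto y_i+\text{constant}.
\]
As a scheme it is $\Aff^8_{\ZZ}$, and its Lie algebra is spanned by the derivations of negative degree. By Proposition~\ref{prop:tangents}, this Lie algebra maps isomorphically onto the negative part of the tangent space $\Hom_S(J,S/J)$.

Choose a set $\mathcal{B}$ of monomials forming a basis of $S/J$. Let $U\subset\HH$ be the affine open subscheme on which $\mathcal{B}$ is a basis of the quotient, see~\cite[Chapter~18]{MS}. Every monomial $\mu$ satisfies
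\begin{equation}\label{eq:chart}
\mu\equiv\sum_{\mu'\in\mathcal{B}}t_{\mu,\mu'}\,\mu'
\end{equation}
modulo the universal ideal. The functions $t_{\mu,\mu'}$ generate $\OO(U)$, which is graded by $\deg t_{\mu,\mu'}=\deg\mu'-\deg\mu$. At $\xi$, tangent vectors of degree $d$ pair with functions of degree $d$.

Let $U^+\subset U$ be cut out by all homogeneous functions of negative degree. The ring $\OO(U^+)$ has no negative part, and its degree zero part is $\OO(U\cap\HH^0)$. So $U^+$ retracts onto $U\cap\HH^0$. It suffices to prove that the action map $G\times U^+\to\HH$ is an open immersion near $(1,\xi)$. By~\cite[Tag~025G]{Stacks}, it is enough that it is \'etale at this point and injective on $K$-points for every field $K$.

\emph{The map is \'etale.} Choose homogeneous functions $\phi_1,\ldots,\phi_8$ of negative degrees whose differentials form a basis of the negative part of the cotangent space of $U$ over $\ZZ$ at $\xi$. Let $U'\supset U^+$ be their zero scheme. The map $(g,\zeta)\mapsto(g,g\zeta)$ identifies $G\times U'$ with the locus in $G\times\HH$ where $g^{-1}\zeta\in U$ and $\phi_i(g^{-1}\zeta)=0$. The Jacobian of these eight equations along $G$ is invertible at $(1,\xi)$. Hence $G\times U'\to\HH$ is \'etale there.

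We claim that $U'=U^+$ near $\xi$. In $\OO(U')$ invert the degree zero functions not vanishing at $\xi$, so that $\xi$ becomes a homogeneous maximal ideal $\mm$. For $d\neq0$, a functional on $(\mm/\mm^2)_d$ is a tangent vector to $U'$ of degree $d$. So $\mm/\mm^2$ has no negative part, and neither has any $\mm^i/\mm^{i+1}$. A function of negative degree thus lies in $\bigcap_i\mm^i$ and vanishes in $\OO_{U',\xi}$. This proves the claim.

\emph{The map is injective.} Let $J'\in U^+(K)$. For this ideal, \eqref{eq:chart} involves only $\mu'$ with $\deg\mu'\succeq\deg\mu$. In particular $J'$ contains all monomials of large total degree, so it is supported at the origin. Consider the elements of $J'$ vanishing to order at least $a$ at the origin, and let $E(J')$ be the space of their parts of total degree $a$.

The degree $(a,0)$ is the largest one of total degree $a$, and $\mathcal{B}$ contains no monomial of this degree. So $x_1^a,x_2^a\in E(J')$. The degree $(0,a)$ is the smallest one of total degree $a$. Since $a<b$, we have $J_{(0,a)}=0$, and $\mathcal{B}$ contains all monomials of this degree. Reduction by \eqref{eq:chart} therefore does not change the $(0,a)$-part of a polynomial of order at least $a$. So $E(J')\subset\mm_x$. Thus the zero set of $E(J')$ is the plane $x_1=x_2=0$.

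If $g\in G(K)$ takes one point of $U^+(K)$ to another, then $g$ preserves both the origin and this plane. Hence $g=1$.
\end{proof}

By a \emph{family of modules} over a local ring $A$ we mean a graded $A\vars$-module which is free of finite rank over $A$.

\begin{proposition}\label{prop:modules}
Let $B$ be a noetherian local ring, containing an element $\lambda$ whose residue is transcendental over the prime field. Let $Q\neq0$ be a family of modules over $B$. Then there are
\begin{enumerate}
\item a point $\xi\in\HH^0$ underlying a framed ideal with $a<b$,
\item a local homomorphism from $A=\OO_{\HH^0,\xi}$ to $B$,
\item a family of modules $Q_A$ over $A$ with $Q_A\otimes_AB\simeq Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\kappa$ be the residue field of $B$, and let $G_\bullet$ be the minimal graded free resolution of $Q$ over $B\vars$. By flatness, $G_\bullet\otimes\kappa$ is the minimal resolution of the finite length module $Q\otimes\kappa$. So $G_\bullet$ has length four, and the dual complex
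\[
0\to G_0^*\to G_1^*\to G_2^*\to G_3^*\to G_4^*
\]
is exact over $\kappa$, hence over $B$, with cokernels that are $B$-free in each degree. Put
\[
P=\ker(G_3^*\to G_4^*)=\coker(G_1^*\to G_2^*).
\]

\emph{The ideal.} Choose $k\geq3$ so that the degrees of the generators of $G_0^*,\ldots,G_3^*$ fit in a square of side $k-2$. Let $r$ be the rank of $G_3$. Put $a=(r+3)k$ and $b=a+1$, and define $F$, $J_0$, $c$ over $B$ by \eqref{eq:frame}. The statement is insensitive to shifting the grading of $Q$, so we assume that all these degrees lie between $c-(k-2,k-2)$ and $c$. For a graded module $N$, let $N_{\leq c}$ be its quotient by all components of degree $\not\leq c$.

The monomials of Lemma~\ref{lem:corner} define a map $\gamma\colon(G_3^*)_{\leq c}\to B\vars/J_0$ of finite free $B$-modules. It is injective over $\kappa$, so it is split injective over $B$. Define an ideal $J_B\supset J_0$ by
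\[
J_B/J_0=\gamma(P_{\leq c}).
\]
Then $B\vars/J_B$ is $B$-free, and we obtain a morphism $\Spec B\to\HH^0$.

Its closed fibre $J\subset S$ is framed. Indeed, $J/J_0$ lives in total degrees at least $a+b-2k+2>b+k$, which gives (a). The module $S/J$ is an extension of $\coker(\gamma\otimes\kappa)$ by $((G_3^*/P)\otimes\kappa)_{\leq c}$. The former is level by Lemma~\ref{lem:corner}. The latter is level because $(G_3^*/P)\otimes\kappa$ embeds in the free module $G_4^*\otimes\kappa$. This gives (b), and we have constructed $\xi$ and $A\to B$.

\emph{The family $Q_A$.} Let $J_A\subset A\vars$ be the universal ideal. Its graded pieces are direct summands of the same ranks as those of $J$. So $J_A$ contains $\mm_x^a+\mm_y^b$, and its piece of degree $(k,k)$ is generated by one form $F_A$, which maps to a unit multiple of $F$. The module
\[
N_A=J_A/(\mm_x^a+\mm_y^b+(F_A))
\]
is the kernel of a surjection of finite free $A$-modules. Hence it is a family of modules, and $N_A\otimes_AB\simeq P_{\leq c}$.

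In the minimal graded free resolution of $N_A$ over $A\vars$, let $L_\bullet$ be the subcomplex spanned by the generators of degree $\leq c$. By flatness, $L_\bullet\otimes_AB$ is a minimal complex of free modules, generated in degrees $\leq c$, which resolves $P_{\leq c}$ in degrees $\leq c$. The same is true of $0\to G_0^*\to G_1^*\to G_2^*$. The usual proof of uniqueness of minimal resolutions uses exactness only in the degrees of the generators. Therefore
\[
(L_2\to L_1\to L_0)\otimes_AB\simeq(G_0^*\to G_1^*\to G_2^*).
\]
The dual complex $L_0^*\to L_1^*\to L_2^*$ becomes $G_2\to G_1\to G_0$ over $B$. So it is exact over $\kappa$, hence over the residue field of $A$. Consequently $Q_A=\coker(L_1^*\to L_2^*)$ is $A$-free in each degree, and $Q_A\otimes_AB\simeq Q$.
\end{proof}

\begin{proposition}\label{prop:incidence}
Let $(Y_\Sigma,\eta)$ be as in Lemma~\ref{lem:mnev} and let $B=\OO_{Y_\Sigma,\eta}$. There is a family of modules $Q\neq0$ over $B$ with the following property. If $A\to B$ is a local homomorphism and $Q\simeq Q_A\otimes_AB$ for a family of modules $Q_A$ over $A$, then $B$ is a retract of $A$.
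\end{proposition}
\begin{proof}
Put $u_0=v_0=0$, and write $f(u,v)$ for $f(1,u,1,v)$. If the line $L_i$ has coordinates $(\rho_0:\rho_1:\rho_2)$, define
\[
f_i=\rho_0x_2y_2+\rho_1x_1y_2+\rho_2x_2y_1,\qquad\Sigma_i=\{0\}\cup\{j\mid(j,i)\in\Sigma\}.
\]
Then $f_i(u_j,v_j)=0$ for all $j\in\Sigma_i$.

\emph{The family $Q$.} Let $E$ be the free $B$-module with basis $e_0,\ldots,e_m$. Let $\widetilde E$ be the graded module with a copy of $E$ in every degree, on which $x_1,y_1$ act as the identity, while $x_2e_j=u_je_j$ and $y_2e_j=v_je_j$. Put
\[
\fq_j=(x_2-u_jx_1,\ y_2-v_jy_1)\quad(0\leq j\leq m),\qquad
\fq_i=(f_i),\quad e_i=\sum_{j\in\Sigma_i}e_j\quad(m<i\leq l).
\]
For $0\leq\nu\leq l$ let $g_\nu=(2\nu,2l-2\nu)$ and $C_\nu=(B\vars/\fq_\nu)(-g_\nu)$. Since $\fq_\nu$ kills $e_\nu$, there is a graded homomorphism $\psi_\nu\colon C_\nu\to\widetilde E$ with $1\mapsto e_\nu$.

Degrees from two different squares $g_\nu+\{0,1\}^2$ are incomparable. Let $\Omega$ be the set of degrees which are $\geq$ some $g_\nu$ but lie in none of the squares. Then $\Omega+\mathbb{N}^2\subset\Omega$. Define a graded module $Q'$ to be $C_\nu$ on the $\nu$-th square, $\widetilde E$ on $\Omega$, and zero elsewhere. A monomial leading from the $\nu$-th square into $\Omega$ acts by $\psi_\nu$ followed by multiplication in $\widetilde E$. Put $h=(2l+2,2l+2)$ and $Q=Q'_{\leq h+(1,1)}$. This is a family of modules. Its ranks on the $\nu$-th square are $1,1,1,1$ for $\nu\leq m$ and $1,2,2,3$ for $\nu>m$.

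\emph{Recovering the configuration.} Let $Q_A$ be as in the statement. Since $A\to B$ is local, whether given elements form a basis or generate can be checked over $B$. Choose a generator $1_\nu$ of $(Q_A)_{g_\nu}$.

For $j\leq m$ there are unique $u_j',v_j'\in A$ such that $x_2-u_j'x_1$ and $y_2-v_j'y_1$ kill $1_j$. They map to $u_j,v_j$. For $i>m$, the forms of degree $(1,1)$ killing $1_i$ make up a direct summand of rank one. Its generator $f_i'$ maps to a unit multiple of $f_i$.

Let $e_\nu'\in(Q_A)_h$ be the product of $1_\nu$ with the monomial in $x_1,y_1$ of degree $h-g_\nu$. It maps to a unit multiple of $e_\nu$. So $e_0',\ldots,e_m'$ is a basis of $(Q_A)_h$, and the elements $x_1y_1e_j'$ form a basis of $(Q_A)_{h+(1,1)}$. For $i>m$ we have $e_i'=\sum_{j\leq m}t_{ij}e_j'$, where $t_{ij}$ is a unit for $j\in\Sigma_i$. Now
\[
0=f_i'e_i'=\sum_{j\leq m}t_{ij}\,f_i'(u_j',v_j')\,x_1y_1e_j',
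\]
so $f_i'(u_j',v_j')=0$ for $j\in\Sigma_i$. The case $j=0$ allows us to write
\[
f_i'(u,v)=\rho_0'(u-u_0')(v-v_0')+\rho_1'(v-v_0')+\rho_2'(u-u_0').
\]
For $j\geq1$ the elements $u_j'-u_0'$ and $v_j'-v_0'$ are units. The lines $(\rho_0':\rho_1':\rho_2')$ and the points $(1:(u_j'-u_0')^{-1}:(v_j'-v_0')^{-1})$ therefore define a morphism $\Spec A\to Y_\Sigma$. Its restriction to $\Spec B$ is the canonical morphism. So it gives a local homomorphism $B\to A$ which is a section of $A\to B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n\geq4$]
Represent a singularity type by $(Y_\Sigma,\eta)$ as in Lemma~\ref{lem:mnev}, and let $B$ be its local ring. Take $Q$ from Proposition~\ref{prop:incidence} and apply Proposition~\ref{prop:modules} with $\lambda=u_1$. Then $B$ is a retract of $\OO_{\HH^0,\xi}$, which is a retract of $\OO_{\HH,\xi}$ by Proposition~\ref{prop:BB}. Lemmas~\ref{lem:spread} and~\ref{lem:monotone} finish the proof.
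\end{proof}

\section{Steinberg symbols and commuting matrices}\label{sec:symbol}

We now turn to dimension three, and we release the notation of Sections~\ref{sec:tangent} and~\ref{sec:BB}. We write $[X,Y]=XY-YX$ and $(X,Y)=XYX^{-1}Y^{-1}$. The following facts hold for a commutative local ring $B$ with infinite residue field, where $\SL(B)=\bigcup_d\SL_d(B)$.
\begin{enumerate}
\item[(K1)] The Steinberg group $\St(B)$ is a central extension of $\SL(B)$ by $K_2(B)$, functorial in $B$~\cite[\S5]{Mil}.
\item[(K2)] If $\diag(a_i)$ and $\diag(b_i)$ lie in $\SL(B)$, then the commutator of their lifts to $\St(B)$ is the product of the symbols $\{a_i,b_i\}$~\cite[\S8]{Mil}.
\item[(K3)] The group $K_2(B)$ is generated by the symbols $\{a,b\}$ with $a,b\in B^\times$. The defining relations are bimultiplicativity and $\{z,1-z\}=1$ for $z,1-z\in B^\times$~\cite{vdK,NS}.
\end{enumerate}

\subsection{The symbol}

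Let $A$ be a local $\FF_p$-algebra with infinite residue field. Let $W=W_2(A)$ be the ring of Witt vectors of length two, with Teichm\"uller map $c\mapsto[c]$ and Verschiebung $V$. The kernel $\fa=V(A)$ of $W\to A$ has square zero. It is thus an $A$-module, with $c\cdot V(w)=V(c^pw)$. Put
\[
B=W[s]/(s^p,s\fa)=W\times_AA[s]/(s^p).
\]
An element of $B$ has the form $a=a_0+a_1s+\cdots+a_{p-1}s^{p-1}$, with $a_0\in W$ and $a_i\in A$ for $i>0$. Let $\bar a$ be its image in $B/\fa=A[s]/(s^p)$. Define homomorphisms $\ell\colon B^\times\to\fa$ and $D_i\colon B^\times\to A$ by
\[
a_0=[\bar a_0](1+\ell(a)),\qquad\frac{s}{\bar a}\frac{d\bar a}{ds}=\sum_{i=1}^{p-1}D_i(a)s^i.
\]

\begin{lemma}\label{lem:symbol}
There is a homomorphism $\theta\colon K_2(B)\to\fa$ such that
\begin{equation}\label{eq:symbol}
\theta\{a,b\}=D_1(a)\cdot\ell(b)-D_1(b)\cdot\ell(a)+V\Bigl(\sum_{i=1}^{p-1}\frac{D_i(a)D_{p-i}(b)}{i}\Bigr).
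\end{equation}
\end{lemma}
\begin{proof}
The right side is a homomorphism in each argument. By (K3) we must show that it vanishes for $a=z$ and $b=1-z$. Write $\bar z=c+t$, with $c\in A$ and $t=z_1s+\cdots+z_{p-1}s^{p-1}$. Write $z_0=[c]+e$ with $e\in\fa$. Since $\frac1p\binom pi\equiv(-1)^{i-1}/i$ modulo $p$, the addition law of Witt vectors gives
\[
[c]+[1-c]=1-V(w),\qquad w=\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\,c^{p-i}(1-c)^i.
\]
Hence $\ell(z)=c^{-1}\cdot e$ and $\ell(1-z)=(1-c)^{-1}\cdot(V(w)-e)$. Also $D_1(z)=z_1/c$ and $D_1(1-z)=-z_1/(1-c)$. So the first two terms of \eqref{eq:symbol} add up to
\begin{equation}\label{eq:twoterms}
\frac{z_1}{c(1-c)}\cdot V(w)=V\Bigl(\frac{z_1^p\,w}{c^p(1-c)^p}\Bigr).
\end{equation}

Regard $t$ as an element of $A[[s]]$, with derivative $t'$. Comparing derivatives, we see that
\[
\sum_{i=1}^{p-1}\frac{D_i(z)}{i}s^i\equiv\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\frac{t^i}{c^i}\pmod{s^p}.
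\]
Therefore the sum in \eqref{eq:symbol} is the coefficient of $s^{p-1}$ in
\[
\Bigl(\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\frac{t^i}{c^i}\Bigr)\frac{-t'}{1-c-t}=\sum_{j\geq1}h_jt^jt',\qquad\text{where } h_j\in A,\quad h_{p-1}=\frac{-w}{c^p(1-c)^p}.
\]
For $j<p-1$ the series $t^jt'$ is a derivative, so it has no term $s^{p-1}$. For $j\geq p$ it is divisible by $s^p$. For $j=p-1$ the coefficient of $s^{p-1}$ is $z_1^p$. So the last term of \eqref{eq:symbol} is $V(z_1^ph_{p-1})$, which cancels \eqref{eq:twoterms}.
\end{proof}

\subsection{Commutators}

Let $\widehat G$ be the central extension of $\SL(B)$ by $\fa$ obtained by pushing out $\St(B)$ along $\theta$. All $D_i$ vanish on $W^\times$, so $\theta$ kills the image of $K_2(W)$ by (K3). By (K1), the inclusion $\SL(W)\subset\SL(B)$ lifts to a homomorphism $\sigma\colon\SL(W)\to\widehat G$.

Let $\Gamma$ be the kernel of the map $\SL(B)\to\SL(W)$ given by $s\mapsto0$, so that $\SL(B)=\SL(W)\ltimes\Gamma$. Let $N\subset\SL(W)$ be the kernel of $\SL(B)\to\SL(B/\fa)$. It is abelian and consists of the matrices $1+u$, where $u$ is traceless with entries in $\fa$. Since $s\fa=0$, the groups $\Gamma$ and $N$ commute. Taking commutators of lifts to $\widehat G$ thus defines a pairing $\chi\colon\Gamma\times N\to\fa$.

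\begin{lemma}\label{lem:pairing}
For $\gamma=1+\gamma_1s+\cdots\in\Gamma$ and $1+u\in N$ we have $\chi(\gamma,1+u)=\tr(\gamma_1u)$.
\end{lemma}
\begin{proof}
Both sides are homomorphisms in each argument, and both are invariant under simultaneous conjugation by $\SL(W)$. So the elements $\gamma$ for which the formula holds for all $u$ form a subgroup $\Gamma'\subset\Gamma$ normalized by $\SL(W)$. Let $E_{ij}$ denote the matrix units.

Let $\gamma$ be diagonal. For diagonal $u$ the formula follows from (K2) and \eqref{eq:symbol}. For $i\neq j$, choose a diagonal matrix in $\SL(W)$ which conjugates $E_{ij}$ to $\tau E_{ij}$, with $\tau-1$ a unit. It commutes with $\gamma$, so $\chi(\gamma,1+(\tau-1)eE_{ij})=0$ for all $e\in\fa$. Hence both sides vanish for $u\in\fa E_{ij}$. Thus $\Gamma'$ contains all diagonal elements of $\Gamma$.

For $1\leq q<p$, consider the elements of $\Gamma'$ congruent to $1$ modulo $s^q$. Their coefficients of $s^q$ form an additive group of traceless matrices over $A$. It contains all traceless diagonal matrices and is stable under conjugation. For distinct $i,j,l$ and $c\in A$, conjugation by $1+E_{ij}$ changes $c(E_{ii}-E_{ll})$ by $-cE_{ij}$. So this group contains all traceless matrices. Descending induction on $q$ gives $\Gamma'=\Gamma$.
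\end{proof}

\begin{proposition}\label{prop:reciprocity}
Let $X,Y,Z\in\GL_d(B)$ commute modulo $\fa$. Write $X=X_0+X_1s+\cdots$, and likewise for $Y$ and $Z$. Let $g$ be the image of $X_0Y_0Z_0$ in $\GL_d(A)$. Then in $\fa$ we have
\[
\tr\bigl(g^{-1}X_1[Y_0,Z_0]\bigr)+\tr\bigl(g^{-1}Y_1[Z_0,X_0]\bigr)+\tr\bigl(g^{-1}Z_1[X_0,Y_0]\bigr)=0.
\]
\end{proposition}
\begin{proof}
Replacing $X$ by $\diag(X,\det X^{-1})$, and likewise $Y$ and $Z$, does not change the traces. So we assume $X,Y,Z\in\SL(B)$. The commutator $(Y,Z)$ lies in $N$, so it equals its constant term:
\[
(Y,Z)=(Y_0,Z_0)=1+[Y_0,Z_0]Y_0^{-1}Z_0^{-1}.
\]
Write $X=X_0\gamma_X$ with $\gamma_X=1+X_0^{-1}X_1s+\cdots\in\Gamma$. By Lemma~\ref{lem:pairing}, the first of the three traces equals $\chi(\gamma_X,(Y,Z))$. The other two are obtained by cyclic permutation.

The preimage of $N$ in $\widehat G$ is the abelian normal subgroup $\widehat N=\sigma(N)\times\fa$. Let $\pi\colon\widehat N\to\fa$ be the projection. Choose lifts $x,y,z\in\widehat G$ of $X,Y,Z$. Conjugation by $\sigma(X_0)$ preserves $\pi$. So for $n\in\widehat N$ lying over $\nu\in N$ we have
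\[
\pi(xnx^{-1})=\pi(n)+\chi(\gamma_X,\nu),\quad\text{that is,}\quad\pi\bigl((n,x)\bigr)=-\chi(\gamma_X,\nu).
\]
The Hall--Witt identity, valid in any group, reads
\[
\bigl((x,y),\,yzy^{-1}\bigr)\,\bigl((y,z),\,zxz^{-1}\bigr)\,\bigl((z,x),\,xyx^{-1}\bigr)=1.
\]
The elements $x,y,z$ commute modulo the abelian group $\widehat N$, so the three conjugates may be replaced by $z$, $x$, $y$. Applying $\pi$ gives the result.
\end{proof}

\subsection{The commuting equations}\label{ssec:equations}

Let $\kk$ be an algebraically closed field of characteristic $p$. Let $P=W(\kk)[[T_1,\ldots,T_e]]$ with $e\geq3d^2$, and let $\nn$ be its maximal ideal. Start with three commuting $d\times d$ matrices over $\kk$. Lift them to $W(\kk)$ and add the variables $T_1,\ldots,T_{3d^2}$ to their entries, one to each. We obtain matrices $X,Y,Z$ over $P$. Let $I\subset\nn$ be the ideal generated by the entries of their commutators. These entries are the partial derivatives $\partial_if$, $i\leq3d^2$, of $f=\tr(X[Y,Z])$.

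\begin{proposition}\label{prop:vanishing}
Let $A$ be a local $\FF_p$-algebra with infinite residue field and let $\tilde\psi\colon P\to W_2(A)$ be a ring homomorphism. Suppose that the kernel $\fb$ of the induced map $\psi\colon P\to A$ contains $I$. Let $G\in I$ satisfy
\[
\partial_jG\in I+(p)+\fb^{p-1}\qquad\text{for all }j.
\]
Then $\tilde\psi(G)=0$.
\end{proposition}
\begin{proof}
Adding constant scalar matrices to $X,Y,Z$ changes neither $f$ nor $I$, so we assume that $X,Y,Z$ are invertible. Write $G=v(f)$ for a derivation $v=\sum_{i\leq3d^2}v_i\partial_i$ of $P$. Explicitly,
\begin{equation}\label{eq:vf}
G=\tr(v(X)[Y,Z])+\tr(v(Y)[Z,X])+\tr(v(Z)[X,Y]).
\end{equation}
Since $v(\partial_jf)=\partial_jG-\sum_i(\partial_jv_i)\partial_if$, we have $v(I)\subset I+(p)+\fb^{p-1}$.

Put $g=XYZ$. Let $D$ be the $P$-linear combination of $\partial_1,\ldots,\partial_{3d^2}$ with $D(X)=gv(X)$, $D(Y)=gv(Y)$ and $D(Z)=gv(Z)$. Modulo $I$ the matrix $g$ commutes with $X,Y,Z$. So $D([X,Y])\equiv g\,v([X,Y])$ modulo $I$, and likewise for the other commutators. Hence $D(I)\subset I+(p)+\fb^{p-1}$. By induction,
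\[
D^j(I)\subset I+(p)+\fb^{p-j}\subset\fb\qquad\text{for }1\leq j\leq p-1.
\]

By the Leibniz rule, the map
\[
P\to B,\qquad h\mapsto\tilde\psi(h)+\sum_{j=1}^{p-1}\frac{\psi(D^jh)}{j!}s^j
\]
is a ring homomorphism. We have just seen that it sends $I$ into $\fa$. So Proposition~\ref{prop:reciprocity} applies to the images of $X,Y,Z$. The image of $X$ is $\tilde\psi(X)+\psi(g)\psi(v(X))s+\cdots$, and similarly for $Y,Z$. By \eqref{eq:vf}, the resulting identity says that $\tilde\psi(G)=0$.
\end{proof}

\begin{corollary}\label{cor:notin}
We have $p\notin I+\nn^p$.
\end{corollary}
\begin{proof}
Suppose that $p=G+h$ with $G\in I$ and $h\in\nn^p$. Let $\tilde\psi\colon P\to W_2(\kk)$ be the $W(\kk)$-algebra map sending all $T_i$ to zero, so that $\fb=\nn$. Since $\partial_jG=-\partial_jh\in\nn^{p-1}$, Proposition~\ref{prop:vanishing} gives $\tilde\psi(G)=0$. Also $\tilde\psi(h)\in p^pW_2(\kk)=0$. Hence $p=0$ in $W_2(\kk)$, which is false.
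\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $\kk$ be an algebraic closure of the residue field of $\xi$. The point gives a finite quotient of $\kk[x_1,x_2,x_3]$, say of dimension $d$. Form $P$ and $I$ from its three multiplication matrices. By Nakayama's lemma, $X,Y,Z$ make $(P/I)^d$ a cyclic module over $(P/I)[x_1,x_2,x_3]$. So it is the coordinate ring of a flat deformation of the subscheme, and we get a local homomorphism from the local ring of $\xi$ to $P/I$. If $p\in\mm^p$, then $p\in I+\nn^p$, contrary to Corollary~\ref{cor:notin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n\leq3$]
We have $p=0$ in the local ring of any representative of the singularity type of $\Spec\FF_p$. The same then holds in any local ring having it as a retract. By Theorem~\ref{thm:three} and Lemma~\ref{lem:monotone}, no local ring of $\Hilb(\Aff^n_{\ZZ})$ with $n\leq3$ has $p=0$.
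\end{proof}

\section{Corollaries and examples}\label{sec:after}

\begin{corollary}[Answer to Question~\ref{q:charp}]\label{cor:lift}
Let $p$ be a prime.
\begin{enumerate}
\item For $n\geq4$ there is a finite subscheme of $\Aff^n$, over a finite field of characteristic $p$, which deforms over no local ring with $p\neq0$.
\item Let $\kk$ be algebraically closed of characteristic $p$. Every finite subscheme of $\Aff^3_{\kk}$, and every commuting triple of matrices over $\kk$, deforms over an Artin local ring $(A,\mm)$ with residue field $\kk$ in which $\mm^p=0$ and $p\neq0$. For $p=2$ it lifts to $W_2(\kk)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, some nonempty open subscheme of $\Hilb(\Aff^n_{\ZZ})$ maps to an $\FF_p$-scheme. Any of its closed points proves (1). For (2) take $A=P/(I+\nn^p)$ and use Corollary~\ref{cor:notin}. If $p=2$, the quotient of $A$ by a vector space complement of $2A$ in $\mm$ is $W_2(\kk)$.
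\end{proof}

The failure in dimension three is not confined to singularity types with $p$-torsion.

\begin{example}
The condition $p\in\mm^p$ depends only on the singularity type. Indeed, let $A\to A'$ be the map of local rings induced by a smooth morphism. Dividing $A'$ by lifts of a regular system of parameters of the closed fibre gives a faithfully flat local $A$-algebra whose maximal ideal is generated by $\mm_A$. Hence $\mm_{A'}^p\cap A=\mm_A^p$.

So Theorem~\ref{thm:three} excludes the type of $\Spec\ZZ[t]/(t^p-p)$ at the ideal $(t)$: none of its representatives is a retract of an open subscheme of $\Hilb(\Aff^3_{\ZZ})$. This type is regular and flat over $\ZZ$.
\end{example}

We finish with the algebra of Theorem~\ref{thm:equichar}.

\begin{example}\label{ex:Lambda}
Take variables $a_{ij},b_{ij}$ with $1\leq i\leq2p-1$ and $0\leq j\leq p$. We call $i$ the \emph{block} of the variable. Put
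\[
\mu_{ij}=\prod_{j'\neq j}a_{ij'}b_{ij'},\qquad g=\sum_{i,j}\mu_{ij}.
\]
Let $\Lambda$ be the quotient of $\FF_p[a_{ij},b_{ij}]$ by $g$, by all first partial derivatives of $g$, and by the squares of the variables. Let $\varepsilon$ be the $p$-th elementary symmetric polynomial in the $\mu_{ij}$. We claim that $\varepsilon\neq0$ in $\Lambda$.

Call a monomial \emph{good} if it is a product of $p$ monomials $\mu_{ij}$ from distinct blocks. Let $\Phi$ be the linear functional on the polynomial ring which is $1$ on good monomials and $0$ on all others. Two monomials $\mu_{ij}$ from one block share a variable, so
\[
\Phi(\varepsilon)=\binom{2p-1}{p}(p+1)^p=1\in\FF_p.
\]
It remains to check that $\Phi$ kills the ideal of $\Lambda$. It kills multiples of squares, since good monomials are squarefree. Let $m$ be a monomial.

If some term of $mg$ is good, then $m$ is a product of $p-1$ monomials $\mu_{ij}$ from distinct blocks. There are $p$ other blocks, so $mg$ has exactly $p(p+1)$ good terms.

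For a variable $u$ of block $i$, the derivative $\partial g/\partial u$ has $p$ terms $\mu_{ij}/u$. Suppose that $m\mu_{ij}/u$ is good. Any other $\mu_{ij'}$ omits two variables of $\mu_{ij}$, so the part of $m\mu_{ij}/u$ in block $i$ is $\mu_{ij}$. Thus the part of $m$ in block $i$ is $u$, and all $p$ terms of $m\,\partial g/\partial u$ are good.

In each case the number of good terms is divisible by $p$, which proves the claim.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:equichar}]
Suppose that a representative $Y$ of the type of $\Spec\Lambda$ is a retract of an open subscheme of $\Hilb(\Aff^3_{\FF_p})$. Some nonempty scheme is smooth over both $Y$ and $\Spec\Lambda$, see~\cite[\S2]{Jel20}. Extend scalars to $\kk=\overline{\FF}_p$ and complete at a $\kk$-point of this scheme. We find that $A=\Lambda\otimes\kk$ is a retract, as a $\kk$-algebra, of a power series ring over a complete local ring of $\Hilb(\Aff^3_{\kk})$.

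The scheme of commuting triples with a cyclic vector is smooth and surjective over the Hilbert scheme, and it is open in the product of the commuting scheme with an affine space. Hence $A$ is a retract of $P/(I+(p))$ for some $P$ and $I$ as in Section~\ref{ssec:equations}. Let $\psi\colon P\to A$ be the resulting map. Lift it to a $W(\kk)$-algebra map $\tilde\psi\colon P\to W_2(A)$ by $T_i\mapsto[\psi(T_i)]$.

Let $\mathbf{u}$ be a tuple in $P$ lifting the images of the variables $a_{ij},b_{ij}$ under $A\to P/(I+(p))$. Regard $g$ as a polynomial over $\ZZ$. Its value and the values of its partial derivatives at $\mathbf{u}$ lie in $I+(p)$. Write $g(\mathbf{u})=G+ph$ with $G\in I$. By the chain rule, $\partial_jG\in I+(p)$ for all $j$. Proposition~\ref{prop:vanishing} yields
\[
g(\tilde\psi(\mathbf{u}))=p\,\tilde\psi(h)=V(\psi(h)^p).
\]

On the other hand, $\tilde\psi(\mathbf{u})$ is congruent to $([a_{ij}],[b_{ij}])$ modulo the square zero ideal $V(A)$, and the partial derivatives of $g$ vanish in $A$. Hence $g(\tilde\psi(\mathbf{u}))=\sum[\mu_{ij}]$. The first component of this Witt vector is $g=0$. The second is the value of the integral polynomial $\frac1p\bigl(\sum\mu_{ij}^p-(\sum\mu_{ij})^p\bigr)$. Since $\mu_{ij}^2=0$, this value is $-(p-1)!\,\varepsilon=\varepsilon$.

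Therefore $\varepsilon=\psi(h)^p$. All $p$-th powers in $A$ lie in $\kk$, because the squares of the variables vanish. But $\varepsilon$ is a nonzero nilpotent by Example~\ref{ex:Lambda}. This is a contradiction.
\end{proof}

\end{document}
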